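\documentclass[reqno]{amsart}

\usepackage{amssymb}
\usepackage{enumitem}
\usepackage{hyperref}

\newtheorem*{theorem}{Theorem}
\newtheorem*{proposition}{Proposition}
\newtheorem{lemma}{Lemma}
\newtheorem*{definition}{Definition}
\newtheorem*{example}{Example}
\newtheorem*{remark}{Remark}
\newtheorem*{SP}{Subspace problem}

\newcommand{\R}{{\mathbb R}}
\newcommand{\C}{{\mathbb C}}
\newcommand{\E}{\mathrm{e}}
\newcommand{\I}{\mathrm{i}}
\newcommand{\im}{\mathrm{Im}}
\newcommand{\Ai}{\mathrm{Ai}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cK}{\mathcal{K}}

\begin{document}

\title[Universality at a soft edge]{A necessary and sufficient condition for universality at a soft edge}
\author{Claude}
\date{Autonomous unpublished manuscript}

\keywords{Unitary ensembles, Airy kernel, Tracy--Widom law, de Branges spaces}
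\subjclass[2020]{Primary 60B20, 42C05; Secondary 46E22, 30D20}

\begin{abstract}
We determine when the eigenvalues of a unitary invariant random matrix ensemble with H\"older continuous potential converge to the Airy point process at a square root edge: this happens precisely if the rescaled weight becomes flat. In particular, the Tracy--Widom law holds for convex potentials of class $C^{1,\beta}$ with $\beta>1/2$, whereas it can fail for $\beta=1/2$.
\end{abstract}

\maketitle

\section*{Results}

Let $V$ be a real-valued, locally H\"older continuous function on $\R$ such that $V(x)/\log|x|\to\infty$ as $|x|\to\infty$, and let $h_1,h_2,\ldots$ be measurable functions with values in a fixed compact subinterval of $(0,\infty)$. With the weight $\varrho_n=h_n\E^{-nV}$ we associate random points $x_1,\ldots,x_n$ whose joint density is proportional to
\begin{align*}
 \prod_{i<j}(x_i-x_j)^2\prod_{j=1}^n\varrho_n(x_j).
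\end{align*}
These are the eigenvalues in a unitary invariant ensemble of Hermitian matrices. They form a determinantal process with respect to $\varrho_n(x)dx$, whose kernel $\cK_n(z,w)$ is the sum of $p(z)p(w)$ over the first $n$ orthonormal polynomials $p$.

The macroscopic distribution of the points is the equilibrium measure $\nu$. This is the probability measure with compact support $S$ for which, with a suitable constant $c_V$, the function
\begin{align*}
 g(z)=\int\log|z-t|\,d\nu(t)+c_V
\end{align*}
is continuous on $\C$ and satisfies (see \cite[Chapter~I]{ST})
\begin{align}\label{eqnEq}
 2g\leq V\ \text{ on }\R,\qquad 2g=V\ \text{ on }S.
\end{align}

\begin{definition}
A point $b\in S$ is called a regular edge if, in a neighborhood of $b$, the measure $\nu$ has a density $\psi$ that vanishes to the right of $b$ and satisfies
\begin{align*}
 \psi(b-t)\sim\frac{\kappa}{\pi}\sqrt{t},\qquad t\downarrow0,
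\end{align*}
for some $\kappa>0$.
\end{definition}

Fix a regular edge $b$ and put
\begin{align*}
 \ell_n=(\kappa n)^{-2/3},\qquad \lambda=\int\frac{d\nu(t)}{b-t}.
\end{align*}
The rescaled points $\xi_j=(x_j-b)/\ell_n$ are again determinantal, with reference measure and kernel given by
\begin{align*}
 d\mu_n(x)&=h_n(b+\ell_nx)\,\E^{-n(V(b+\ell_nx)-V(b)-2\lambda\ell_nx)}dx,\\
 K_n(z,w)&=\ell_n\,\E^{-nV(b)-n\lambda\ell_n(z+w)}\,\cK_n(b+\ell_nz,b+\ell_nw).
\end{align*}
The universality problem asks when they converge to the Airy point process, that is, to the determinantal process with respect to Lebesgue measure with kernel
\begin{align*}
 K_{\Ai}(z,w)=\int_0^\infty\Ai(z+t)\Ai(w+t)\,dt=\frac{\Ai(z)\Ai'(w)-\Ai'(z)\Ai(w)}{z-w}.
\end{align*}
Our main result answers this question.

\begin{theorem}[Universality]
At a regular edge, the following are equivalent:
\begin{enumerate}[label=\emph{(\roman*)}, leftmargin=*, widest=ii]
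\item The point processes $\{\xi_1,\ldots,\xi_n\}$ converge in distribution, with respect to the vague topology, to the Airy point process.
\item For every bounded interval $I$, the ratio $\mu_n(I)/\mu_n([-1,0])$ converges to the length of $I$.
\end{enumerate}
In this case, $\mu_n([-1,0])K_n$ converges to $K_{\Ai}$ locally uniformly on $\C^2$.
\end{theorem}

Condition (ii) only concerns the weight at distances of order $\ell_n$ from $b$. The theorem requires no derivative of $V$ and no continuity of $h_n$. The support $S$ may have infinitely many components, and its other edges may be singular.

For the largest eigenvalue we obtain the following. Here $F_2(s)$ denotes the Tracy--Widom distribution function \cite{TW}, the probability that the Airy point process has no points in $(s,\infty)$.

\begin{proposition}[Tracy--Widom law]
Let $b=\max S$ and let $h_n=h$ be independent of $n$ and continuous at $b$. Suppose that $b$ is a regular edge, that $2g<V$ on $(b,\infty)$, and that $V$ is differentiable at $b$ with
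\begin{align}\label{eqnFlat}
 V(b+t)=V(b)+V'(b)t+o\bigl(|t|^{3/2}\bigr),\qquad t\to0.
\end{align}
Then \emph{(i)} and \emph{(ii)} hold, and
\begin{align*}
 \mathbb{P}\Bigl(\max_j x_j\leq b+\ell_ns\Bigr)\to F_2(s),\qquad s\in\R.
\end{align*}
All assumptions on $V$ are satisfied if $V$ is convex and continuously differentiable, and $V'$ is H\"older continuous near $b$ with an exponent $\beta>1/2$.
\end{proposition}

The exponent $1/2$ cannot be admitted, nor can $o$ be replaced by $\OO$ in~\eqref{eqnFlat}.

\begin{example}
Let $h_n=1$ and consider the convex potential
\begin{align*}
 V(x)=\frac{x^2}{2}+\max(x-2,0)^{3/2},
\end{align*}
whose derivative is locally H\"older continuous with exponent $1/2$. By~\eqref{eqnEq}, the equilibrium measure is the semicircle law, as it is for the potential $x^2/2$. Thus $b=2$ is a regular edge with $\kappa=\lambda=1$. The measures $\mu_n$ converge to $\exp(-\max(x,0)^{3/2})dx$, so that \emph{(i)} fails.

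The Tracy--Widom law fails as well. For $s\leq0$, the probability that $\max_j\xi_j\leq s$ equals the corresponding probability for the potential $x^2/2$ divided by $Z_n$, the mean of $\prod_j\exp(-\max(\xi_j,0)^{3/2})$ for that potential. The upper limit of $Z_n$ is at most $1-(1-\E^{-1})(1-F_2(1))<1$.
\end{example}

\begin{remark}
Left edges are covered by reflection. We make no claim about edges at which the density vanishes at a different rate, or about orthogonal, symplectic and general beta ensembles.
\end{remark}

\subsection*{Earlier work}
For real analytic potentials, soft edge universality follows from the Riemann--Hilbert analysis of Deift, Kriecherbauer, McLaughlin, Venakides and Zhou \cite{DKMVZ}; see also \cite{PS}, \cite{DG}. McLaughlin and Miller \cite{MM} extended this method to potentials with two Lipschitz continuous derivatives. To our knowledge, theirs is the weakest general smoothness assumption under which the Airy limit was known. Bourgade, Erd\H{o}s and Yau \cite{BEY} treat beta ensembles with potentials of class $C^4$.

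Much more is known away from soft edges. Lubinsky \cite{Lu1} showed that universality in the bulk follows from local conditions on the weight, Levin and Lubinsky \cite{LL2} carried this over to varying weights, and Lubinsky \cite{Lu2} brought de Branges spaces into the subject. For a fixed measure, the work of Eichinger, Luki\'c and Simanek \cite{ELS} and of Eichinger, Luki\'c and Woracek \cite{ELW} culminated in necessary and sufficient conditions in the bulk and at hard edges. Our condition (ii) is the counterpart of their condition on tangent measures. Their limit kernels are of exponential type, whereas the Airy kernel has order $3/2$.

The closest predecessor of our theorem is due to Levin and Lubinsky \cite{LL3}. Working with non-analytic weights and normal families of entire functions, they proved that convergence to the Airy kernel follows from convergence on the diagonal. The latter remained a hypothesis, and the problem of obtaining the Airy limit itself under local conditions has, as far as we know, been open; see \cite{Lu3} for a survey. The H\"older exponent $1/2$ already occurs in the order of magnitude estimates of \cite{LL1}.

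\subsection*{A uniqueness problem for spaces of entire functions}
We take our method from Eckhardt's solution of a coupling problem for entire functions \cite{Eck}. There, every solution gives rise to de Branges spaces inside one fixed $L^2$ space. The ordering theorem shows that the spaces of two solutions are nested, and a normalization forces the solutions to agree. Together with an a priori bound and Montel's theorem, this uniqueness yields convergence, and so takes over the role of a Riemann--Hilbert analysis.

In our situation the ambient space is $L^2(\R)$. Using the principal branch, we set
\begin{align*}
 \Lambda(z)=\exp\Bigl(-\frac{2}{3}z^{3/2}\Bigr).
\end{align*}
We write $F^\#(z)=\overline{F(\bar z)}$, and say that a function is of bounded type if it is a quotient of two bounded analytic functions on the upper half-plane.

\begin{SP}
Find a nonzero closed subspace $\cH$ of $L^2(\R)$ that consists of entire functions, has bounded point evaluations, is invariant under $F\mapsto F^\#$, and has the following properties.
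\begin{enumerate}[leftmargin=*, widest=W]
\item[{\em (D)}] Division: If $F\in\cH$ vanishes at $w\in\C$, then $F(z)/(z-w)$ belongs to $\cH$.
\item[{\em (G)}] Growth: The quotient $F/\Lambda$ is of bounded type for every $F\in\cH$.
\item[{\em (N)}] Normalization: The norm $N(y)$ of the evaluation at $\I y$ satisfies
\begin{align*}
 \log N(y)=\log|\Lambda(\I y)|+o(\sqrt{y}),\qquad y\to\infty.
\end{align*}
\end{enumerate}
\end{SP}

\begin{proposition}[Uniqueness]
Every solution of the subspace problem coincides with the space whose reproducing kernel is $K_{\Ai}(z,\bar w)$.
\end{proposition}

The point is that (G) and (N) tolerate polynomial errors. Crude potential theory therefore suffices to verify them for all limits of the kernels $K_n$, and the exact asymptotics come from uniqueness.

\section*{Proofs}

We begin with the results on entire functions that will be quoted. A de Branges function is an entire function $E$ with $|E(z)|>|E(\bar z)|$ for $\im(z)>0$. The associated Hilbert space $\cH(E)$ has the reproducing kernel
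\begin{align*}
 \frac{E(z)E^\#(\bar w)-E^\#(z)E(\bar w)}{2\pi\I(\bar w-z)},
\end{align*}
and $F/E$ is of bounded type for all $F\in\cH(E)$.
\begin{itemize}[leftmargin=*]
\item \emph{Characterization} \cite[Theorem~23]{dB}. A nonzero Hilbert space of entire functions is isometrically equal to some $\cH(E)$ if point evaluations are bounded, if $F\mapsto F^\#$ is an isometry of the space, and if $F(z)(z-\bar w)/(z-w)$ is an element with the same norm as $F$ whenever an element $F$ has the non-real zero $w$.
\item \emph{Ordering theorem} \cite[Theorem~35]{dB}. Let $\cH(E_1)$ and $\cH(E_2)$ be isometrically contained in the same $L^2$ space on $\R$. If $E_1/E_2$ is of bounded type and has no real zeros or poles, then one of the two spaces contains the other.
\item \emph{Krein's theorem} \cite[Chapter~6]{RR}. If $\phi$ is entire and $\phi$ and $\phi^\#$ are of bounded type, then $\phi$ has exponential type and $\log^+|\phi(x)|/(1+x^2)$ is integrable.
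\end{itemize}

Since the Fourier transform of $\Ai$ has modulus one, the Airy transform
\begin{align*}
 (Uf)(x)=\int\Ai(x+t)f(t)\,dt
\end{align*}
defines a unitary operator on $L^2(\R)$. For $s\in\R$, the closed subspace $\cA_s=UL^2(s,\infty)$ consists of entire functions and has the reproducing kernel $K_{\Ai}(z+s,\bar w+s)$. Hence $\cA_s=\cH(E_s)$, where the function
\begin{align*}
 E_s(z)=\sqrt{\pi}\bigl(\Ai(z+s)+\I\,\Ai'(z+s)\bigr)
\end{align*}
has no real zeros. The classical asymptotics of the Airy function show that $E_0(z)/\Lambda(z)=\OO(1+|z|^{1/4})$ in the upper half-plane, so that $E_0/\Lambda$ is of bounded type. Because $\cA_s$ and $\cA_0$ have a nonzero element in common, the same is true of $E_s/\Lambda$. The norm $N_s(y)$ of the evaluation at $\I y$ in $\cA_s$ is given by
\begin{align*}
 N_s(y)^2=-\frac{|\Ai(s+\I y)|^2}{y}\,\im\frac{\Ai'(s+\I y)}{\Ai(s+\I y)}.
\end{align*}
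The same asymptotics therefore yield
\begin{align}\label{eqnNs}
 \log N_s(y)=\log|\Lambda(\I y)|-s\sqrt{y/2}+\OO(\log y),\qquad y\to\infty.
\end{align}

\begin{proof}[Proof of uniqueness]
Let $\cH$ be a solution. If $F\in\cH$ has the non-real zero $w$, then
\begin{align*}
 F(z)\frac{z-\bar w}{z-w}=F(z)+(w-\bar w)\frac{F(z)}{z-w}
\end{align*}
belongs to $\cH$ by (D) and has the same modulus as $F$ on $\R$. Thus $\cH=\cH(E)$ for some de Branges function $E$. Repeated use of (D) shows that the elements of $\cH$ have no common zero, so $E$ has no real zeros. By (G), the quotient $E/\Lambda$ is of bounded type, and hence so is $E/E_s$ for every $s$. According to the ordering theorem, $\cH$ is comparable with each $\cA_s$.

For $s>0$, the inclusion $\cH\subseteq\cA_s$ would give $N\leq N_s$, which contradicts (N) and~\eqref{eqnNs}. For $s<0$, the inclusion $\cA_s\subseteq\cH$ is impossible for the same reason. Therefore
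\begin{align*}
 \cA_0=\overline{\bigcup_{s>0}\cA_s}\subseteq\cH\subseteq\bigcap_{s<0}\cA_s=\cA_0. &\qedhere
\end{align*}
\end{proof}

We now turn to the ensembles. An affine change of variables and the addition of a constant to $V$ leave $\mu_n$ and $K_n$ unchanged. We may thus assume that $b=0$, $V(0)=0$ and $\kappa=1$, and we write $\ell=n^{-2/3}$. The letters $C$ and $c$ stand for positive constants that do not depend on $n$, which is always taken large enough.

Choose $\delta\in(0,1)$ such that $\nu$ has the density $\psi$ on $(-\delta,\delta)$, with $\psi(t)=0$ and $c\sqrt{t}\leq\psi(-t)\leq C\sqrt{t}$ for $0<t<\delta$. On the disc $|z|<\delta$, slit along the negative axis, we define the analytic function
\begin{align*}
 \gamma(z)=\int\log\Bigl(1-\frac{z}{t}\Bigr)d\nu(t).
\end{align*}
Its real part is $g$, since $g(0)=0$. As $g$ is continuous and $\nu$ has no atoms, $\gamma$ extends continuously to both sides of the slit.

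\begin{lemma}\label{lem1}
Uniformly in the argument of $z$, one has
\begin{align}\label{eqnGamma}
 \gamma(z)=\lambda z-\frac{2}{3}z^{3/2}+o\bigl(|z|^{3/2}\bigr),\qquad z\to0.
\end{align}
Moreover, there is an $\alpha\in(0,1)$ such that $V$ is H\"older continuous with exponent $\alpha$ in a neighborhood of $S$ and, for $0\leq y\leq1$,
\begin{align}
 2g(x\pm\I y)-V(x)&\leq Cy^\alpha, && x\in\R,\label{eqnGlob}\\
 2g(x\pm\I y)-V(x)&\leq C\bigl(y|x|^{1/2}+y^{3/2}\bigr), && |x|\leq\delta/2.\label{eqnLoc}
\end{align}
\end{lemma}

\begin{proof}
We have
\begin{align*}
 \gamma(z)-\lambda z=\int_0^\delta\Bigl(\log\Bigl(1+\frac{z}{t}\Bigr)-\frac{z}{t}\Bigr)\psi(-t)\,dt+\OO\bigl(|z|^2\bigr).
\end{align*}
If $\psi(-t)$ is replaced by $\sqrt{t}/\pi$ and $\delta$ by $\infty$, then the integral equals $-\frac23z^{3/2}$, as one sees by differentiating. After the substitution $t=|z|\tau$, the difference of the two integrals is $|z|^{3/2}$ times an integral that tends to zero by dominated convergence. A majorant independent of the argument of $z$ is $C\tau^{-3/2}$ for $\tau\geq2$ and $C(\tau^{-1}+|\log|1-\tau||)\sqrt{\tau}$ for $\tau<2$. This proves~\eqref{eqnGamma}.

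Since $g$ grows logarithmically, the left-hand side of~\eqref{eqnGlob} is negative for $|x|\geq R$ if $R$ is large. We may assume that $S\subset[-R,R]$, and take $\alpha$ to be a H\"older exponent of $V$ on $[-R-1,R+1]$. For $|x|\leq R$ and all real $t$ we then have
\begin{align*}
 2g(t)\leq V(x)+C|t-x|^\alpha.
\end{align*}
This follows from~\eqref{eqnEq} if $|t-x|\leq1$, and from the growth of $g$ otherwise. In the upper half-plane, $g$ is the Poisson integral of its boundary values, because this holds for each $\log|z-t|$ with $t\in\R$. Integrating the last inequality against the Poisson kernel gives~\eqref{eqnGlob}.

Finally, \eqref{eqnEq} implies that
\begin{align*}
 2g(x+\I y)-V(x)\leq\int\log\Bigl(1+\frac{y^2}{(x-t)^2}\Bigr)d\nu(t).
\end{align*}
For $|x|\leq\delta/2$, the region $|t|\geq\delta$ contributes at most $Cy^2$. On the remaining part we use $\psi(t)\leq C(|x|^{1/2}+|x-t|^{1/2})$ to arrive at~\eqref{eqnLoc}.
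\end{proof}

Let $\cB_n$ be the space of all functions
\begin{align*}
 F(z)=P(\ell z)\E^{-n\lambda\ell z},\qquad \deg P<n,
\end{align*}
with the norm $\|\cdot\|_n$ of $L^2(\mu_n)$. Then $\ell\|F\|_n^2=\int|P|^2\varrho_n\,dx$, and the reproducing kernel of $\cB_n$ is $K_n(z,\bar w)$. By~\eqref{eqnGamma}, the functions
\begin{align*}
 \Lambda_n(z)=\exp\bigl(n\gamma(\ell z)-n\lambda\ell z\bigr)
\end{align*}
converge to $\Lambda$ uniformly on bounded parts of the slit plane, both sides of the slit included. We note that
\begin{align}\label{eqnQuot}
 |F(z)/\Lambda_n(z)|=|P(\ell z)|\,\E^{-ng(\ell z)}.
\end{align}
In view of~\eqref{eqnEq}, the density of $\mu_n$ is at most $C|\Lambda_n|^{-2}$ on $(-\delta/\ell,\delta/\ell)$ and at least $c|\Lambda_n|^{-2}$ on $(-\delta/\ell,0]$. In particular, these densities are locally uniformly bounded, and $c\leq\mu_n([-1,0])\leq C$.

The next two lemmas provide the a priori bounds. They adapt standard tools, namely the Bernstein--Walsh and Nikolskii inequalities and the discretization of potentials \cite{ST}, \cite{To}. What matters here is that all losses are polynomial in the rescaled variable rather than in $n$.

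\begin{lemma}\label{lem2}
Every polynomial $P$ of degree less than $n$ satisfies
\begin{align}\label{eqnNik}
 |P(z)|^2\E^{-2ng(z)}\leq Cn^{1/\alpha}\int|P|^2\varrho_n\,dx,\qquad z\in\C.
\end{align}
Furthermore, there are an integer $k$ and numbers $\varepsilon_n\to0$ such that for every $F\in\cB_n$ there is an $f\in L^2(-\infty,0)$ with $\|f\|_{L^2}\leq C\|F\|_n$ and
\begin{align}\label{eqnCauchy}
 \biggl|\frac{F(z)}{\Lambda_n(z)(1+\sqrt{z})^k}-\int_{-\infty}^0\frac{f(t)}{t-z}\,dt\biggr|\leq\varepsilon_n\|F\|_n
\end{align}
for all $z\notin(-\infty,0]$ with $|z|\leq\delta/(4\ell)$.
\end{lemma}

\begin{proof}
The function $|P|\E^{-ng}$ is continuous, subharmonic off $S$ and vanishes at infinity. It therefore attains its maximum at some $x_0\in S$. Put $r=n^{-1/\alpha}$. For $|z-x_0|\leq r$, we get from~\eqref{eqnGlob} and the H\"older continuity of $V$ that
\begin{align*}
 2g(z)\leq V(x_0)+C/n=2g(x_0)+C/n,
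\end{align*}
and hence $|P(z)|\leq C|P(x_0)|$. By Cauchy's estimate, $|P(x)|\geq|P(x_0)|/2$ for $|x-x_0|\leq cr$. On this interval we also have $\varrho_n\geq c\,\E^{-2ng(x_0)}$, and~\eqref{eqnNik} follows.

Now let $G=F\Lambda_n^{-1}(1+\sqrt{z})^{-k}$ and apply Cauchy's formula on the slit disc of radius $\delta/(2\ell)$. Note that $|1+\sqrt{z}|\geq\max(1,|z|^{1/2})$. By~\eqref{eqnEq} and~\eqref{eqnQuot}, the boundary values of $G$ on either side of the slit have $L^2$ norm at most $C\|F\|_n$. We let $2\pi\I f$ be their difference, extended by zero. On the circle, \eqref{eqnQuot} and~\eqref{eqnNik} give
\begin{align*}
 |G|\leq Cn^{1/(2\alpha)-k/3}\|F\|_n,
\end{align*}
so that any $k>3/(2\alpha)$ will do.
\end{proof}

If $d(z)$ denotes the distance from $z$ to $(-\infty,0]$, then~\eqref{eqnCauchy} and the Cauchy--Schwarz inequality imply
\begin{align}\label{eqnUpper}
 |F(z)|\leq C\|F\|_n|\Lambda_n(z)|(1+|z|)^{k/2}\bigl(1+d(z)^{-1/2}\bigr)
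\end{align}
for the same $z$. Since $\log|F|$ is subharmonic and $\log d$ is locally integrable, averaging over discs of radius one shows that the unit balls of the spaces $\cB_n$ are locally uniformly bounded on all of $\C$. Consequently, the kernels $K_n$ are locally uniformly bounded on $\C^2$.

\begin{lemma}\label{lem3}
There are an integer $m$ and functions $F_n\in\cB_n$ such that
\begin{align*}
 |F_n(x)|^2\frac{d\mu_n}{dx}(x)&\leq\frac{C}{(1+|x|)^2}, && x\in\R,\\
 |F_n(\I y)|&\geq c\,y^{-m-\pi}|\Lambda_n(\I y)|, && 1\leq y<\delta/\ell.
\end{align*}
\end{lemma}

\begin{proof}
Let $Q$ be a polynomial of degree $n$ with real zeros such that the number of zeros in $(-\infty,t]$ is the integer part of $n\nu((-\infty,t])$. The difference $\Delta(t)$ of these two quantities has compact support and modulus at most one. An integration by parts shows that the function $u(z)=\log|Q(\ell z)|-ng(\ell z)$ satisfies
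\begin{align*}
 |\nabla u(z)|=\biggl|\int\frac{\Delta(\ell t)}{(z-t)^2}\,dt\biggr|\leq\frac{\pi}{\im(z)},\qquad\im(z)>0.
\end{align*}
We multiply $Q$ by a constant so that $u(\I)=0$. Then $u(\I y)\geq-\pi\log y$ for $y\geq1$.

Put $M=3/(2\alpha)$. For real $x$, write $X=1+|x|$ and $z_x=x+\I X^{-M}$. Integrating the gradient along the polygon with vertices $\I$, $\I X$, $x+\I X$ and $z_x$, we obtain
\begin{align}\label{eqnu}
 u(z_x)\leq\pi+\pi(M+2)\log X.
\end{align}
We also have
\begin{align}\label{eqnShift}
 n\bigl(2g(\ell z_x)-V(\ell x)\bigr)\leq C.
\end{align}
For $|\ell x|\leq\delta/2$, this follows from~\eqref{eqnLoc} because $n\ell^{3/2}=1$ and $M\geq1/2$. Otherwise we have $X\geq cn^{2/3}$, and it follows from~\eqref{eqnGlob}.

Fix an integer $m\geq\pi(M+2)+1$. Since $n\nu([-R\ell,0])$ tends to $2R^{3/2}/(3\pi)$, there is an $R$ such that $Q(\ell z)$ has $m$ zeros $s_1,\ldots,s_m$ in $[-R,0]$ for all large $n$. We define the polynomial $P$ and the function $F_n\in\cB_n$ by
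\begin{align*}
 P(\ell z)=\frac{Q(\ell z)}{(z-s_1)\cdots(z-s_m)},\qquad F_n(z)=P(\ell z)\E^{-n\lambda\ell z}.
\end{align*}
As $P$ has only real zeros, $|P(\ell x)|\leq|P(\ell z_x)|$. Moreover, $|z_x-s_j|\geq cX$ for all $x$. Together with~\eqref{eqnu} and~\eqref{eqnShift}, this gives
\begin{align*}
 |F_n(x)|^2\frac{d\mu_n}{dx}(x)\leq C|P(\ell z_x)|^2\E^{-nV(\ell x)}\leq C\E^{2u(z_x)}X^{-2m}\leq CX^{-2}.
\end{align*}
Lastly, \eqref{eqnQuot} shows that $|F_n(\I y)/\Lambda_n(\I y)|\geq\E^{u(\I y)}(y+R)^{-m}$.
\end{proof}

By these bounds and Montel's theorem, every sequence of indices has a subsequence along which $K_n$ converges locally uniformly to some $K$ and $\mu_n$ converges vaguely to some $\omega(x)dx$, where $\omega$ is locally bounded and has a positive integral over $[-1,0]$. We call $(K,\omega)$ a limit pair, and denote by $\cB$ the Hilbert space of entire functions with reproducing kernel $K(z,\bar w)$. Part of the norm may escape to infinity in this limit, so we have to distinguish two spaces, much as in \cite[Lemma~1]{Eck}.

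\begin{lemma}\label{lem4}
For every limit pair, one has
\begin{align}\label{eqnContr}
 \int|F|^2\omega\,dx\leq\|F\|^2_{\cB},\qquad F\in\cB.
\end{align}
The functions for which equality holds form a closed subspace $\cB_0$ that is invariant under $F\mapsto F^\#$. Moreover:
\begin{enumerate}[label=\emph{(\alph*)}, leftmargin=*]
\item If $F\in\cB$ vanishes at $w\in\C$, then $F(z)/(z-w)$ belongs to $\cB_0$.
\item For every $F\in\cB$, the quotient $F/\Lambda$ is of bounded type and
\begin{align*}
 |F(\I y)|\leq C\|F\|_{\cB}\,y^{k/2}|\Lambda(\I y)|,\qquad y\geq1.
\end{align*}
\item Some $F\in\cB_0$ satisfies $|F(\I y)|\geq c\,y^{-m-\pi}|\Lambda(\I y)|$ for $y\geq1$.
\end{enumerate}
\end{lemma}

\begin{proof}
All limits are taken along the given subsequence. We use two general facts.

First, if $F_n\in\cB_n$ have bounded norms and converge pointwise to $F$, then $F\in\cB$ and $\|F\|_{\cB}\leq\liminf\|F_n\|_n$. Indeed, a function $F$ belongs to $\cB$ with norm at most $a$ precisely if the kernel $a^2K(z,\bar w)-F(z)\overline{F(w)}$ is positive semi-definite, and this property survives the limit.

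Second, every $F\in\cB$ is a locally uniform limit of functions $F_n\in\cB_n$ with $\|F_n\|_n\to\|F\|_{\cB}$. For a finite sum $\sum a_jK(\cdot\,,w_j)$ one can take $\sum a_jK_n(\cdot\,,w_j)$. Such sums are dense, and the general case follows by a diagonal argument.

The second fact and the vague convergence of $\mu_n$ give~\eqref{eqnContr}. Thus $\cB_0$ is the null space of a bounded non-negative Hermitian form, and so it is a closed subspace. Both facts together show that $F\mapsto F^\#$ is an isometry of $\cB$, which then preserves $\cB_0$.

Suppose now that $G_n\in\cB_n$ converge locally uniformly to $G$ and that
\begin{align}\label{eqnTight}
 \lim_{R\to\infty}\limsup_{n\to\infty}\int_{|x|>R}|G_n|^2d\mu_n=0.
\end{align}
Then $\|G_n\|_n^2$ tends to $\int|G|^2\omega\,dx$, so the first fact and~\eqref{eqnContr} imply that $G\in\cB_0$.

To prove (a), we may assume that $F\neq0$ and approximate it by $F_n$ as in the second fact. By Hurwitz's theorem, $F_n$ has a zero $w_n$ with $w_n\to w$. The functions $G_n(z)=F_n(z)/(z-w_n)$ belong to $\cB_n$ and converge locally uniformly to $F(z)/(z-w)$. They satisfy~\eqref{eqnTight}, since the integral there is at most $CR^{-2}\|F_n\|_n^2$ for large $R$. In the same way, (c) follows by passing to a convergent subsequence of the functions in Lemma~\ref{lem3}.

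For (b), we approximate $F$ once more and pass to a weak limit of the corresponding functions $f$ in~\eqref{eqnCauchy}. It follows that $F\Lambda^{-1}(1+\sqrt{z})^{-k}$ is the Cauchy integral of a square integrable function. It thus lies in the Hardy space $H^2$ of the upper half-plane, and $F/\Lambda$ is of bounded type. The estimate is the limit of~\eqref{eqnUpper}.
\end{proof}

\begin{proof}[Proof of universality]
Condition (ii) holds precisely if $\omega$ is constant in every limit pair. The $r$-point correlation measure of the points $\xi_j$ is
\begin{align}\label{eqnCorr}
 \det\bigl(K_n(t_i,t_j)\bigr)_{i,j=1}^r\,d\mu_n(t_1)\cdots d\mu_n(t_r).
\end{align}
By Hadamard's inequality, its density is at most $C_I^r$ on $I^r$ for every bounded interval $I$. Hence (i) is equivalent to the vague convergence of all the measures~\eqref{eqnCorr} to those of the Airy point process. In one direction, one passes to the limit in the Fredholm series of the Laplace functional. In the other, one uses that all moments of the number of points in $I$ are bounded.

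{\em Sufficiency.}
Let $(K,\omega)$ be a limit pair with constant $\omega$, which is then the limit of $\mu_n([-1,0])$ along the subsequence. On $\cB_0$, the norm of $\cB$ is $\sqrt{\omega}$ times the norm of $L^2(\R)$. By Lemma~\ref{lem4}, the space $\cB_0$ is therefore a solution of the subspace problem: (D) follows from (a), (G) from (b), and (N) from (b) and (c). We conclude that $\cB_0=\cA_0$.

It remains to see that $\cB=\cB_0$. Let $F\in\cB$, which lies in $L^2(\R)$ by~\eqref{eqnContr}. After subtracting an element of $\cA_0$, we may assume that $F(\I)=0$. Then $G(z)=F(z)/(z-\I)$ belongs to $\cA_0$ by (a). If $\varphi$ is a smooth function with compact support in $(-\infty,0)$, then the Airy equation gives $x\,U\varphi=U(\varphi''-t\varphi)$, and hence
\begin{align*}
 \langle F,U\varphi\rangle_{L^2}=\bigl\langle G,U(\varphi''-t\varphi+\I\varphi)\bigr\rangle_{L^2}=0.
\end{align*}
Thus $F$ is orthogonal to $UL^2(-\infty,0)$, which means that $F\in\cA_0$.

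We have shown that $\omega K=K_{\Ai}$. If (ii) holds, then this applies to every limit pair. This proves that $\mu_n([-1,0])K_n\to K_{\Ai}$, and (i) follows from~\eqref{eqnCorr}.

{\em Necessity.}
Suppose that (i) holds and let $(K,\omega)$ be a limit pair. Comparing the first two correlation functions, we get, almost everywhere on $\R$ and $\R^2$ respectively,
\begin{align*}
 K(x,x)\omega(x)=K_{\Ai}(x,x),\qquad K(x,y)^2\omega(x)\omega(y)=K_{\Ai}(x,y)^2.
\end{align*}
By (a) and (c), the elements of $\cB$ have no common zero, so that $K(z,\bar z)>0$ for all $z\in\C$. The same is true of $K_{\Ai}$. Hence $\omega=\phi^{-2}$ almost everywhere for a positive real analytic function $\phi$. By analyticity and positivity on the diagonal,
\begin{align*}
 K(x,y)=\phi(x)\phi(y)K_{\Ai}(x,y),\qquad x,\,y\in\R.
\end{align*}
For any real $y$, this identity extends $\phi$ to the meromorphic function
\begin{align*}
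 \phi(z)=\frac{K(z,y)}{\phi(y)K_{\Ai}(z,y)}.
\end{align*}
Given $z$, we can choose $y$ such that neither kernel vanishes at $(z,y)$. Therefore $\phi$ is entire and has no zeros. Both $K(\cdot\,,y)/\Lambda$ and $K_{\Ai}(\cdot\,,y)/\Lambda$ are of bounded type, and hence so is $\phi=\phi^\#$. By Krein's theorem, $\phi$ has exponential type, so $\phi(z)=\E^{a_0+a_1z}$ with real $a_0$ and $a_1$. The integrability of $\log^+|\phi(x)|/(1+x^2)$ forces $a_1=0$. Thus $\omega$ is constant, which proves (ii).
\end{proof}

For the largest eigenvalue, we also have to rule out points far to the right.

\begin{proof}[Proof of the Tracy--Widom law]
We keep the normalizations made above. Since $V=2g$ on $(-\delta,0]$, a comparison of~\eqref{eqnFlat} with~\eqref{eqnGamma} shows that $V'(0)=2\lambda$. The density of $\mu_n$ therefore converges to $h(0)$ locally uniformly, so that (ii) and (i) hold.

The same two expansions give $V(t)-2g(t)\sim\frac43t^{3/2}$ as $t\downarrow0$. By assumption, we thus have $V(t)-2g(t)\geq ct^{3/2}$ on $(0,\delta/4]$ and $V-2g\geq c$ on $[\delta/4,\infty)$. For $1\leq x\leq\delta/(4\ell)$, it follows from~\eqref{eqnUpper} that
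\begin{align*}
 K_n(x,x)\frac{d\mu_n}{dx}(x)\leq Cx^k\E^{-n(V-2g)(\ell x)}\leq Cx^k\E^{-cx^{3/2}}.
\end{align*}
By~\eqref{eqnNik}, the mean number of points $x_j$ beyond $\delta/4$ is at most
\begin{align*}
 Cn^{1/\alpha}\int_{\delta/4}^\infty\E^{-n(V-2g)}dt\leq Cn^{1/\alpha}\E^{-c(n-1)}\int_{\delta/4}^\infty\E^{-(V-2g)}dt,
\end{align*}
which tends to zero. Hence the upper limit of the probability that some $\xi_j$ exceeds $L$ tends to zero as $L\to\infty$. By (i), the probability that no $\xi_j$ lies in $(s,L]$ converges to that for the Airy point process. Letting $L\to\infty$ proves the first claim.

Finally, let $V$ be convex and continuously differentiable, with $V'$ H\"older continuous near $b$ with exponent $\beta\in(1/2,1]$. Then~\eqref{eqnFlat} is immediate. For such potentials it is known \cite[Sections~IV.1 and~IV.3]{ST} that $S$ is an interval $[a,b]$, on which $\nu$ has the density
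\begin{align*}
 \psi(x)=\frac{\sqrt{(x-a)(b-x)}}{2\pi^2}J(x),\qquad J(x)=\int_a^b\frac{V'(t)-V'(x)}{t-x}\frac{dt}{\sqrt{(t-a)(b-t)}}.
\end{align*}
For $t$ and $x$ near $b$, the integrand is at most $C(|t-x|^{\beta-3/2}+|b-t|^{\beta-3/2})$. This bound is uniformly integrable, so $J(x)\to J(b)<\infty$ as $x\uparrow b$. We have $J(b)>0$, since otherwise $V'$ would be constant on $[a,b]$ and $\psi$ would vanish. Thus $b$ is a regular edge. On $[b,\infty)$, the function $V-2g$ is non-negative and strictly convex and vanishes at $b$, so it is positive on $(b,\infty)$.
\end{proof}

\end{document}
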